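\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\Nm}{\mathbf{N}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Ind}{\mathrm{Ind}}

\begin{document}

\title[The torsion conjecture in the CM-case]{On the torsion conjecture for elliptic curves with complex multiplication}
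\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Bouganis and Venjakob \cite{BV} deduced the non-commutative Main Conjecture of \cite{CFKSV} for a CM-elliptic curve $E/\Q$ from the torsion conjecture, which they had to assume. At an ordinary prime $p$ the dual Selmer group of $E$ over $\Q(E[p^\infty])$ is a direct sum of $(p-1)^2$ modules, and the torsion conjecture is a separate assertion about each of them. We prove it for at least $(\frac12-o(1))(p-1)^2$ of these summands as $p\to\infty$, by showing that they vanish. As far as we know, earlier results reach only $O(p)$ of them.

The argument works for the ray class fields $K(Np)$ of any imaginary quadratic field $K$ in which $p$ splits, and it gives Iwasawa's conjecture $\mu=0$ for asymptotically at least half of their characters. For the CM-modular forms attached to $E$ we obtain the torsion conjecture and the Main Conjecture, normalised by the CM-period, on asymptotically at least a quarter of the blocks, on average over the weight. This falls short of the full torsion conjecture, which we do not prove.

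\section{The torsion conjecture and its summands}\label{sec1}

Let $E/\Q$ be an elliptic curve with complex multiplication by the ring of integers $\cO$ of $K$, and let $\psi$ be its Gr\"o{\ss}encharacter. Let $p\geq5$ be a prime of good ordinary reduction, so that $p=\fp\bar\fp$ in $K$. We regard $\bar\Q$ as a subfield of $\C$ and fix an embedding $\bar\Q\hookrightarrow\C_p$ inducing $\fp$. The valuation $v$ of $\C_p$ is normalised by $v(p)=1$.

Put $F_\infty=\Q(E[p^\infty])$, $\cG=\Gal(F_\infty/\Q)$ and $\mathcal H=\Gal(F_\infty/\Q_{cyc})$. Let $X$ be the Pontryagin dual of the $p$-primary Selmer group of $E$ over $F_\infty$, and let $X(p)$ be its $p$-primary torsion submodule.

\begin{conj}[Torsion conjecture, \cite{CFKSV}]\label{tors}
The module $X/X(p)$ is finitely generated over $\Z_p[[\mathcal H]]$.
\end{conj}

The action on torsion points identifies $G_E=\Gal(F_\infty/K)$ with
\[
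(\cO\otimes\Z_p)^\times=\Delta_E\times G_1,\qquad \Delta_E=(\cO/p)^\times,\quad G_1\cong\Z_p^2 .
\]
Let $\hat\psi:G_E\to\Z_p^\times$ be the character on $E[\fp^\infty]$. Let $\cX_E$ be the Galois group of the maximal abelian pro-$p$ extension of $F_\infty$ unramified outside $\fp$. By \cite[Prop.~2.2]{BV}, whose proof does not use Conjecture \ref{tors}, the module $X$ is induced from $\cX_E\otimes\hat\psi^{-1}$. Hence
\begin{equation}\label{decomp}
X\cong\bigoplus_{\theta\in\widehat{\Delta}_E}X_\theta,\qquad X_\theta:=\Ind_{G_E}^{\cG}\big(\cX_E^\theta\otimes\hat\psi^{-1}\big),
\end{equation}
and Conjecture \ref{tors} holds for $X$ if and only if it holds for every $X_\theta$.

\begin{rem}
For each $\theta$ the conjecture is a question about the $\mu$-invariant along the cyclotomic $\Z_p$-extension. The theorems of Gillard \cite{Gi} and Schneps \cite{Sc} treat the $\Z_p$-extension unramified outside $\fp$, and that of Hida \cite{Hi} treats the anticyclotomic one. The theorem of Ferrero and Washington \cite{FW} concerns only characters coming from $\Q$.

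There has been recent progress in the cyclotomic direction for modular forms. He and Yan \cite{HY} treat the primes $2$ and $3$. Geng and Zhai \cite{GZ} prove $\mu=0$ over $\Q_{cyc}$ for a fixed elliptic curve and all large $p$. They, and Pa\c{s}ol and \c{T}urca\c{s} \cite{PT}, also obtain vanishing for many twists by powers of the Teichm\"uller character. In \eqref{decomp} all such twists together account for $p-1$ summands.
\end{rem}

\section{Regular characters}\label{sec2}

In this section $K$ is any imaginary quadratic field and $N\geq3$ is a fixed integer. The prime $p=\fp\bar\fp$ is split in $K$ and large in terms of $K$ and $N$. Implied constants depend only on $K$ and $N$.

We compare the $p$-adic valuation of a product of $L$-values with its absolute value. This principle is old: it underlies the bound for the index of irregularity that follows from Carlitz \cite{Ca}. Coates, Liang and Sujatha \cite{CLS} used it for CM-elliptic curves. Closest to our result are \cite[Thm.~8.2]{GZ} and \cite[Thm.~4]{PT}, which apply it to the twists of a newform by Dirichlet characters. The proportion $\frac12$ already appears in \cite{PT}.

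Write $\Cl(\mathfrak m)$ and $K(\mathfrak m)$ for the ray class group and the ray class field, and put $h=\#\Cl(N)$. No unit other than $1$ is congruent to $1$ modulo $N$. So there is an exact sequence
\[
1\longrightarrow(\cO/p)^\times\longrightarrow\Delta:=\Cl(Np)\longrightarrow\Cl(N)\longrightarrow1 ,
\]
in which $y\in(\cO/p)^\times$ goes to the class of $(\alpha)$ with $\alpha\equiv1\bmod N$ and $\alpha\equiv y\bmod p$. The order $h(p-1)^2$ of $\Delta$ is prime to $p$. For $K_\infty=K(Np^\infty)$ we therefore have $G:=\Gal(K_\infty/K)=\Delta\times G_1$ with $G_1\cong\Z_p^2$.

Let $\cX$ be the Galois group of the maximal abelian pro-$p$ extension of $K_\infty$ unramified outside $\fp$. For $\theta\in\widehat\Delta$ put $\cX^\theta=\cX\otimes_{\Z_p[\Delta]}\Z_p[\theta]$. Let $D$ be the ring of integers of the completed maximal unramified extension of $\Q_p$.

Let $\cF$ be the set of Hecke characters $\varphi$ modulo $Np$ with $\varphi((\alpha))=\alpha$ for $\alpha\equiv1\bmod Np$. We fix a character $\varphi_0$ of the same kind modulo $N$, so that $\cF=\varphi_0\widehat\Delta$. For $\varphi\in\cF$ we put
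\[
L(\varphi)=\sum_{(\fa,Np)=1}\varphi(\fa)^{-1}\Nm\fa^{-s}\Big|_{s=0},
\]
defined by analytic continuation. This is a central value. We define characters $\chi_\varphi$ of $(\cO/\fp)^\times$ and $\chi'_\varphi$ of $(\cO/\bar\fp)^\times$ by
\[
\varphi((\alpha))=\alpha\,\chi_\varphi(\alpha)\chi'_\varphi(\alpha)\qquad(\alpha\equiv1\bmod N,\ (\alpha,p)=1).
\]
The set $\cF$ is stable under $\varphi\mapsto\varphi^\sigma=\sigma\circ\varphi$ for $\sigma\in\Gal(\bar\Q/K)$. It is also stable under $\varphi\mapsto\varphi^*$, where $\varphi^*(\fa)=\overline{\varphi(\bar\fa)}$, and $L(\varphi^*)=\overline{L(\varphi)}$.

Each $\varphi$ gives a character $\hat\varphi$ of $G$ taking the value $\varphi(\fa)$ on the Artin symbol $\sigma_\fa$. Its values lie in $D^\times$, because $\varphi(\fa)^{\#\Delta}\in\Z_p^\times$ and $p\nmid\#\Delta$. The map $\varphi\mapsto\theta_\varphi:=\hat\varphi|_\Delta$ is a bijection from $\cF$ to $\widehat\Delta$.

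As in \cite[II.1.4, II.4.2]{dS} we fix, independently of $p$, an elliptic curve over $K(N)$ with Gr\"o{\ss}encharacter $\varphi_0\circ\Nm_{K(N)/K}$, and a Weierstrass model of it with period lattice $\Lambda_0=\Omega N\cO$. Since $p$ is large, this model has good reduction above $p$.

Call $\theta$ \emph{exceptional} if it is unramified at $\fp$ or at $\bar\fp$, or if it is the Teichm\"uller character. There are $O(p)$ such characters, and we shall discard them. Write $\tau(\chi)$ for the Gauss sum of a character $\chi$ of $\Fp^\times$.

\begin{thm}[Katz, Yager, de Shalit, Rubin, Perrin-Riou]\label{known}
There is a measure $\cL\in D[[G]]$, with components $\cL_\theta\in D[[G_1]]$, such that the following hold.
\begin{enumerate}
\item[(i)] If $\varphi\in\cF$ and $\chi_\varphi\neq1$, then
\[
v\Big(\int_G\hat\varphi\,d\cL\Big)=v\big(\tau(\chi_\varphi^{\pm1})\big)+v\big(L(\varphi)/\Omega\big).
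\]
The sign is fixed by the normalisation of the reciprocity map.
\item[(ii)] For non-exceptional $\theta$, the module $\cX^\theta$ is a finitely generated torsion module over $\Z_p[\theta][[G_1]]$, and its characteristic power series divides $\cL_\theta$ in $D[[G_1]]$.
\item[(iii)] The module $\cX$ has no non-zero pseudo-null submodule.
\end{enumerate}
\end{thm}

\begin{proof}
We take for $\cL$ the measure $\mu(N\bar\fp^\infty)$ of \cite[Thm.~II.4.14]{dS}; see also \cite[Thm.~2.3]{BV}. In its interpolation formula for type $(1,0)$, the remaining factors are the $p$-adic period, $\varphi_0(\fp)/p$ and a root of unity. All of them are units, which gives (i). Part (ii) is one divisibility of the two-variable main conjecture \cite[Thm.~4.1]{Ru}, combined with \cite{Ya} and \cite[III.1]{dS}. For (iii) see \cite{PR} and \cite[Thm.~5.3]{Ru}.
\end{proof}

We call $\theta$ \emph{regular} if it is not exceptional and $\cL_\theta$ is a unit. By (ii) and (iii),
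\begin{equation}\label{regzero}
\cX^\theta=0\quad\text{for every regular }\theta .
\end{equation}
Put $m(\varphi)=v(\int_G\hat\varphi\,d\cL)$. Since $D$ is unramified over $\Z_p$, this is a non-negative \emph{integer} or $\infty$. Since $D[[G_1]]$ is a local ring, $\cL_{\theta_\varphi}$ is a unit if and only if $m(\varphi)=0$. So it is enough to bound the mean of $m(\varphi)$.

For a lattice $\Lambda\subset\C$ and $z\notin\Lambda$, let $E_1(z,\Lambda)$ be the value at $s=0$ of $\sum_{\lambda\in\Lambda}(z+\lambda)^{-1}|z+\lambda|^{-2s}$. This function is odd and $\Lambda$-periodic in $z$, and homogeneous of degree $-1$ in $(z,\Lambda)$. It differs from the Weierstrass function $\zeta(z,\Lambda)$ by an $\mathbb R$-linear function of $z$; see \cite[II.3.1]{dS}.

\begin{lem}\label{alg}
There are a positive integer $C_0$ and a finite set $\Sigma\subset\bar\Q^\times$, both independent of $p$, such that for every $\varphi\in\cF$:
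\begin{enumerate}
\item[(i)] $C_0p^3L(\varphi)/\Omega$ is an algebraic integer;
\item[(ii)] for $\sigma\in\Gal(\bar\Q/K)$ we have $\sigma(L(\varphi)/\Omega)=u\,L(\varphi^\sigma)/\Omega$, where $u$ is a root of unity times an element of $\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\fc$ be an integral ideal prime to $Np$. The integral ideals in its class in $\Delta$ are the ideals $(\alpha)\fc$ with $\alpha\in1+Np\fc^{-1}$, and $\alpha$ is unique. Put $z_0=\Omega/p$, a primitive $Np$-division point of $\Lambda_0$. Summing over representatives of $\Delta$ we obtain
\[
pL(\varphi)/\Omega=\sum_{\fc}\varphi(\fc)^{-1}E_1(z_0,\fc^{-1}\Lambda_0).
\]
By \cite[II.1.5, II.1.6, II.3.3]{dS}, the number $e=E_1(z_0,\Lambda_0)$ lies in $K(Np)$, and
\[
E_1(z_0,\fc^{-1}\Lambda_0)=a(\fc)\,e^{\sigma_\fc}.
\]
Here $a(\fc)\in K(N)^\times$ does not depend on $p$. It satisfies $a(\fa\fc)=a(\fc)^{\sigma_\fa}a(\fa)$, and $a((\alpha))=\alpha$ for $\alpha\equiv1\bmod N$. Hence $a(\fc)/\varphi_0(\fc)$ depends only on the class of $\fc$ in $\Cl(N)$. Let $\Sigma$ be the set of inverses of its finitely many values. We have
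\begin{equation}\label{resolvent}
pL(\varphi)/\Omega=\sum_\fc\frac{a(\fc)}{\varphi(\fc)}\,e^{\sigma_\fc}.
\end{equation}
Suppose that $\sigma$ restricts to $\sigma_\fa$ on $K(Np)$. Apply $\sigma$ to \eqref{resolvent} and replace $\fa\fc$ by $\fc$. This gives (ii) with $u=\varphi^\sigma(\fa)/a(\fa)$.

For (i), put $M=Np$. Choose a positive integer $c$ such that $c^2\wp(z,\Lambda_0)$ is the $x$-coordinate on a model $y^2=x^3+Ax+B$ with integral $A$ and $B$. The square of the $M$-th division polynomial has integral coefficients and leading coefficient $M^2$. So $M^2c^2\wp(kz_0)$ is integral for $0<k<M$. For $1\leq k\leq M-2$ put
\[
b_k=E_1((k+1)z_0)-E_1(kz_0)-E_1(z_0).
\]
The addition theorem for $\zeta$ gives $b_k^2=\wp((k+1)z_0)+\wp(kz_0)+\wp(z_0)$, so $Mcb_k$ is integral. As $\sum_kb_k=-Me$, the number $M^2ce$ is integral. Now (i) follows from \eqref{resolvent}.
\end{proof}

Fix integral ideals $\fc_1,\dots,\fc_h$ prime to $N$ which represent $\Cl(N)$. They are prime to $p$, as $p$ is large. Put $\Lambda_i=N\fc_i^{-1}$. Every $x\in\Delta$ is the class of an ideal $(\alpha)\fc_i$, where $\alpha\in1+\Lambda_i$ is determined modulo $p\Lambda_i$. For $\xi\in\widehat\Delta$ we then have
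\begin{equation}\label{Zdef}
L(\varphi_0\xi)=\sum_{x\in\Delta}Z(x)\xi(x)^{-1},\qquad Z(x)=\frac{E_1(\alpha/p,\Lambda_i)}{p\,\varphi_0(\fc_i)} .
\end{equation}

\begin{lem}\label{meansq}
We have $\sum_{\varphi\in\cF}|L(\varphi)|^2\ll p^2\log p$.
\end{lem}

\begin{proof}
We have $|E_1(z,\Lambda_i)|\ll1/\mathrm{dist}(z,\Lambda_i)$. If $\alpha$ is chosen of least absolute value in its class, then $|\alpha|\ll p$ and $|Z(x)|\ll|\alpha|^{-1}$. Hence $\sum_x|Z(x)|^2\ll\log p$. The lemma follows by Parseval's identity.
\end{proof}

\begin{prop}\label{product}
Let $\cS\subset\cF$ be stable under $\Gal(\bar\Q/K)$ and under $*$. Suppose that $L(\varphi)\neq0$ on $\cS$ and that $s:=\#\cS\geq p^2/2$. Then
\[
\frac1s\sum_{\varphi\in\cS}v\big(L(\varphi)/\Omega\big)\leq\frac{\log\log p+O(1)}{2\log p}.
\]
\end{prop}

\begin{proof}
Put $P=\prod_{\varphi\in\cS}L(\varphi)/\Omega\in\bar\Q^\times$. The lattices $\Lambda_0$ and $\bar\Lambda_0=(\bar\Omega/\Omega)\Lambda_0$ both have algebraic invariants. So $\Omega/\bar\Omega$ is an algebraic number, independent of $p$. Stability under $*$ gives $\bar P=(\Omega/\bar\Omega)^sP$.

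Combine this with Lemma \ref{alg}(ii). Every conjugate $P'$ of $P$ over $\Q$ is then $P$ times a root of unity times $s$ factors from a fixed finite subset of $\bar\Q^\times$. These factors are units above $p$, as $p$ is large. Hence
\[
v(P')=v(P),\qquad \log|P'|\leq\log|P|+O(s).
\]
Let $d=[\Q(P):\Q]$. By Lemma \ref{alg}(i), the norm of $C_0^sP$ from $\Q(P)$ to $\Q$ is a non-zero element of $\Z[1/p]$. Its valuation is $d\,v(P)$, so its absolute value is at least $p^{d\,v(P)}$. It follows that
\[
v(P)\log p\leq\log|P|+O(s).
\]
By Lemma \ref{meansq} and the inequality between the geometric and arithmetic means, $\log|P|\leq\frac s2\log\log p+O(s)$.
\end{proof}

We call a non-empty subset $\cF'\subset\cF$ a \emph{family} if it is stable under $\Gal(\bar\Q/K)$ and under $*$, and if $(\chi_\varphi,\chi'_\varphi)$ takes each of its $(p-1)^2$ possible values equally often on $\cF'$. The set $\cF$ itself is a family.

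\begin{thm}\label{main}
In every family $\cF'$, the proportion of those $\varphi$ for which $\theta_\varphi$ is regular is at least
\[
\frac12-\frac{\log\log p+O(1)}{2\log p}.
\]
In particular, $\cX^\theta=0$ for at least this proportion of all characters $\theta$ of $\Gal(K(Np)/K)$.
\end{thm}

\begin{proof}
Let $\cS$ be the set of $\varphi\in\cF'$ with $\chi_\varphi\neq1$, $\chi'_\varphi\neq1$ and $L(\varphi)\neq0$. It is stable under $*$, and by Lemma \ref{alg}(ii) it is stable under $\Gal(\bar\Q/K)$. We have $\#\cF'\geq(p-1)^2$. Theorem \ref{nonvan} in the appendix shows that $\cF'\setminus\cS$ has $O(p^{2-\delta})$ elements for some $\delta>0$. So Proposition \ref{product} applies to $\cS$.

Gauss sums are integral, and $\tau(\chi)\tau(\chi^{-1})=\pm p$ for $\chi\neq1$. Since $\chi_\varphi$ is equidistributed on $\cF'$, we get
\[
\sum_{\varphi\in\cS}v\big(\tau(\chi_\varphi^{\pm1})\big)\leq\sum_{\varphi\in\cF',\ \chi_\varphi\neq1}v\big(\tau(\chi_\varphi^{\pm1})\big)\leq\tfrac12\#\cF' .
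\]
Theorem \ref{known}(i) and Proposition \ref{product} now give
\[
\sum_{\varphi\in\cS}m(\varphi)\leq\Big(\frac12+\frac{\log\log p+O(1)}{2\log p}\Big)\#\cF' .
\]
The $m(\varphi)$ are non-negative integers. So the right-hand side also bounds the number of $\varphi\in\cS$ with $m(\varphi)\neq0$. The complement of $\cS$ and the exceptional characters are absorbed in the error term. The last assertion follows from \eqref{regzero}.
\end{proof}

\begin{cor}\label{class}
For a proportion at least $\frac12-o(1)$ of the characters $\theta$ of $\Gal(K(Np)/K)$, the $\theta$-part of the $p$-class group vanishes for every finite extension $F$ of $K(Np)$ inside $K_\infty$. In particular, the cyclotomic Iwasawa invariants $\mu$ and $\lambda$ of these characters are zero.
\end{cor}

\begin{proof}
Let $F'$ be the Hilbert $p$-class field of $F$. The image of $\cX$ in $\Gal(F'/F)$ has cokernel $\Gal(F'\cap K_\infty/F)$, on which $\Delta$ acts trivially. A regular $\theta$ is non-trivial, so \eqref{regzero} gives $\Gal(F'/F)^\theta=0$.
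\end{proof}

We return to the elliptic curve of Section \ref{sec1}.

\begin{thm}\label{curve}
Let $E/\Q$ have complex multiplication by $\cO$, and let $p$ be a large prime of good ordinary reduction. Then at least
\[
\Big(\frac12-\frac{\log\log p+O_E(1)}{2\log p}\Big)(p-1)^2
\]
characters $\theta$ of $\Delta_E$ are regular. For each of them the summand $X_\theta$ in \eqref{decomp} is zero, and so satisfies the torsion conjecture.
\end{thm}

\begin{proof}
Take for $N$ the conductor of $E$, so that $\psi\in\cF$ and $F_\infty\subset K_\infty$. The subgroup $\Gal(K_\infty/K(N))$ of $G$ maps isomorphically onto $G_E$. Hence $[K_\infty:F_\infty]=h$, which is prime to $p$. Therefore $\cX_E^\theta=\cX^\theta$ for every character $\theta$ of the quotient $\Delta_E$ of $\Delta$.

The projection $\Delta\to\Delta_E$ sends the class of $\fa$ to $\psi(\fa)\bmod p$. It is the identity on the subgroup $(\cO/p)^\times$. So each pair $(\chi_\varphi,\chi'_\varphi)$ occurs exactly once in $\cF_E=\psi\widehat\Delta_E$. This set is stable under $\Gal(\bar\Q/K)$, because $\psi$ takes values in $K$. It is stable under $*$, because $\psi(\bar\fa)=\overline{\psi(\fa)}$ for a curve over $\Q$. Thus $\cF_E$ is a family.

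As $\varphi$ runs through $\cF_E$, the character $\theta_\varphi$ runs through $\widehat\Delta_E$. Now apply Theorem \ref{main} and \eqref{regzero}.
\end{proof}

We end this section with the limits of the argument. The constant $\frac12$ is the mean valuation of a Gauss sum, and we see no way to improve it by estimates of size alone. Moreover, a typical block of $\Z_p[[\cG]]$ contains two of the summands \eqref{decomp}. Theorem \ref{curve} therefore just fails to produce a whole block on which $X$ vanishes. In the next section we obtain whole blocks by letting the weight vary.

\section{Modular forms with complex multiplication}

We keep the curve $E$. For $k\geq2$ let $f_k$ be the newform of weight $k$ attached to $\psi^{k-1}$. We use the Galois lattice $T_k=\Ind_{G_E}^{\cG}\Z_p(\hat\psi^{k-1})$, so that $T_2=T_pE$. If $k-1$ is prime to $p(p-1)$, then $F_\infty$ is exactly the field cut out by $T_k$.

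Let $X(k)$ be the dual of the ordinary Selmer group of $T_k$ over $F_\infty$, defined as in \cite[\S3]{BV}. The absolute Galois group of $F_\infty$ acts trivially on $T_k$, so the proof of \cite[Prop.~3.5]{BV} gives
\begin{equation}\label{Xk}
X(k)\cong\Ind_{G_E}^{\cG}\big(\cX_E\otimes\hat\psi^{1-k}\big).
\end{equation}

Project $\cL$ to $D[[G_E]]$ and apply the twist $g\mapsto\hat\psi^{k-1}(g)g$. This gives an element $\cL(k)\in D[[G_E]]\subset D[[\cG]]$. Up to units and Euler factors at $N$, it is the non-commutative $p$-adic $L$-function of \cite[\S3]{BV}, normalised by the CM-period. The primitive element of \cite{BV} divides $\cL(k)$, so it is a unit in every block in which $\cL(k)$ is one.

Let $\omega_1$ and $\omega_2$ be the Teichm\"uller characters of the factors $(\cO/\fp)^\times$ and $(\cO/\bar\fp)^\times$ of $\Delta_E$. For $a,b\in\Z/(p-1)$ put $\theta_{a,b}=\omega_1^a\omega_2^b$. Then $\hat\psi$ restricts to $\theta_{1,0}$, and complex conjugation interchanges $\theta_{a,b}$ and $\theta_{b,a}$. The \emph{blocks} of $\Z_p[[\cG]]$ are given by the central idempotents $e_{a,b}$ attached to the sets $\{\theta_{a,b},\theta_{b,a}\}$.

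Call a block $e$ \emph{regular for $f_k$} if $eX(k)=0$ and $e\cL(k)$ is a unit of $eD[[\cG]]$. In such a block the torsion conjecture holds. The element $e\cL(k)$ defines a class in $K_1$ of the canonical localisation of \cite{CFKSV}. The Main Conjecture $\partial(e\cL(k))=[eX(k)]_D$ holds as well, both sides being zero.

\begin{thm}\label{forms}
Let $\beta(k)$ be the proportion of the blocks of $\Z_p[[\cG]]$ which are regular for $f_k$. Then
\[
\frac1{p-1}\sum_{k=2}^{p}\beta(k)\geq\frac14-O_E\Big(\frac{\log\log p}{\log p}\Big).
\]
\end{thm}

\begin{proof}
By \eqref{Xk} and \eqref{regzero}, the block $e_{a,b}$ is regular for $f_k$ if both $\theta_{a+k-1,\,b}$ and $\theta_{b+k-1,\,a}$ are regular. The map
\[
(k,a,b)\longmapsto\big((a+k-1,\,b),\ (b+k-1,\,a)\big)
\]
is a bijection from $(\Z/(p-1))^3$ onto the set of ordered pairs of vectors with equal coordinate sums.

Let $g_t$ be the number of regular $\theta_{a,b}$ with $a+b=t$. The number of triples for which both characters are regular is then $\sum_tg_t^2$. By the Cauchy--Schwarz inequality and Theorem \ref{curve},
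\[
\sum_tg_t^2\geq\frac1{p-1}\Big(\sum_tg_t\Big)^2\geq\Big(\frac14-O_E\Big(\frac{\log\log p}{\log p}\Big)\Big)(p-1)^3 .
\]
Passing from ordered pairs $(a,b)$ to blocks changes the proportion by $O(1/p)$.
\end{proof}

\section{Appendix: Galois averages of central values}

Proposition \ref{product} applies only to non-zero $L$-values, so we need to know that few of them vanish. We keep the notation of Section \ref{sec2}. Rohrlich \cite{Ro} treated division towers with a fixed set of ramified primes, whereas here $p$ varies. We use his averaging over Galois conjugates together with a mollifier, a combination due to Chinta \cite{Ch} for Dirichlet twists. The cancellation comes from the following result, in which $e_p(t)=e^{2\pi it/p}$.

\begin{thm}[Bourgain {\cite[Thm.~1]{Bo}}]\label{bourgain}
For every $\epsilon>0$ there is a $\delta>0$ with the following property for all large $p$. Let $k_1,k_2$ be integers such that each of $k_1$, $k_2$ and $k_1-k_2$ has greatest common divisor less than $p^{1-\epsilon}$ with $p-1$. Then, for $(a_1,a_2)\in\Fp^2\setminus\{0\}$,
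\[
\Big|\sum_{u\in\Fp^\times}e_p(a_1u^{k_1}+a_2u^{k_2})\Big|\leq p^{1-\delta}.
\]
\end{thm}

Let $T$ be the number field generated over $K$ by the values of $\varphi_0$. Fix a multiple $m$ of $h$ with $T\cap\Q^{ab}\subset\Q(\mu_m)$. The integer $n=m(p-1)$ annihilates $\Delta$, and we put
\[
J=\{j\in(\Z/n)^\times: j\equiv1\bmod m\}.
\]
This group has order $p^{1-o(1)}$. Each $j\in J$ is induced on $\mu_n$ by an element of $\Gal(\bar\Q/T)$. Hence Lemma \ref{alg}(ii) gives
\begin{equation}\label{orbit}
L(\varphi_0\xi)=0\quad\Longrightarrow\quad L(\varphi_0\xi^j)=0\ \text{ for all }j\in J .
\end{equation}

For a function $c$ on $\Delta$ write
\[
\hat c(\xi)=\sum_xc(x)\xi(x)^{-1},\qquad\|c\|^2=\sum_x|c(x)|^2,\qquad \Pi c(x)=\frac1{\#J}\sum_{j\in J}c(x^j).
\]
The operator $\Pi$ is an orthogonal projection and preserves positivity. The value $\widehat{\Pi c}(\xi)$ is the mean of the $\hat c(\xi^j)$ over $j\in J$.

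Write $x\in\Delta$ as $x=[\fc_i]\,y(x)$ with $y(x)=(y_1,y_2)\in(\cO/p)^\times=\Fp^\times\times\Fp^\times$. In the notation of \eqref{Zdef}, $y(x)$ is $\alpha\bmod p$. The element $w=x^m$ lies in $(\cO/p)^\times$. We call $x$ \emph{$\epsilon$-generic} if $w_1$, $w_2$ and $w_1/w_2$ all have order greater than $p^\epsilon$.

\begin{lem}\label{equi}
For every $\epsilon>0$ there is a $\delta(\epsilon)\in(0,\frac14]$ with the following property. For every $\epsilon$-generic $x$ and every non-trivial additive character $\mathbf e$ of $\cO/p$,
\[
\frac1{\#J}\sum_{j\in J}\mathbf e\big(y(x^j)\big)\ll_\epsilon p^{-\delta(\epsilon)}.
\]
\end{lem}

\begin{proof}
The elements of $J$ are the $j=1+ms$ with $s\in\Z/(p-1)$ and $(1+ms,p-1)=1$. For these, $y(x^j)=y(x)w^s$. By M\"obius inversion, the sum over $J$ is a signed sum, over the squarefree divisors $t$ of $p-1$, of
\[
S_t=\sum_{t\mid1+ms}\mathbf e\big(y(x)w^s\big).
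\]
The range of $s$ is empty or a single class modulo $t$. In the second case
\[
S_t=\frac1t\sum_{r\in\Z/(p-1)}e_p(a_1w_1^{tr}+a_2w_2^{tr})\quad\text{with }(a_1,a_2)\neq0 .
\]
If $t>p^{\epsilon/2}$, then $|S_t|\leq p^{1-\epsilon/2}$. Otherwise $w_1^t$, $w_2^t$ and their ratio have order greater than $p^{\epsilon/2}$. Write $w_1^t=g^{k_1}$ and $w_2^t=g^{k_2}$ for a primitive root $g$, and put $u=g^r$. Theorem \ref{bourgain}, applied with $\epsilon/2$, gives a power saving for $S_t$. This suffices, since $p-1$ has $p^{o(1)}$ divisors and $\#J=p^{1-o(1)}$.
\end{proof}

For $U\geq1$ let $B_U\subset\Delta$ be the set of classes of the integral ideals prime to $Np$ of norm at most $U^2$. It has $O(U^2)$ elements.

\begin{lem}\label{count}
The number of $x\in\Delta$ which are not $\epsilon$-generic is $O(p^{1+2\epsilon})$. For $U\leq p$, the number of those in $B_U$ is $O(p^{2\epsilon}U)$.
\end{lem}

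\begin{proof}
At most $p^{2\epsilon}$ elements of $\Fp^\times$ have order at most $p^\epsilon$, and $w=[\fc_i]^my(x)^m$. So, for fixed $i$, a non-generic $x$ satisfies one of $O(p^{2\epsilon})$ equations of the form $y_1=c$, $y_2=c$ or $y_1=cy_2$.

Under $\Lambda_i/p\Lambda_i\cong\cO/p$, each of these is a non-trivial affine linear congruence modulo $p$ in the two integer coordinates of $\alpha-1\in\Lambda_i$. Such a congruence has $p$ solutions modulo $p$, and $O(U)$ solutions with $|\alpha|\ll U$.
\end{proof}

\begin{lem}\label{ball}
For every $\eta\in(0,\frac12)$ there is a $\delta'>0$ such that $\|\Pi\mathbf 1_{B_U}\|\ll_\eta Up^{-\delta'}$ whenever $p^\eta\leq U\leq2p^{1-\eta}$.
\end{lem}

\begin{proof}
As $\Pi$ is an orthogonal projection,
\[
\|\Pi\mathbf 1_{B_U}\|^2=\sum_{x\in B_U}\Pi\mathbf 1_{B_U}(x).
\]
Take $\epsilon=\eta/4$. By Lemma \ref{count}, the non-generic $x$ contribute $O(p^{\eta/2}U)$, which is $O(U^2p^{-\eta/2})$.

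Now let $x$ be $\epsilon$-generic and lie above $[\fc_i]$. Then all $x^j$ lie above $[\fc_i]$. For $y\in\cO/p$ let $(t_1,t_2)\in\Fp^2$ be the coordinates of $y-1$ in a fixed basis of $\Lambda_i$. With $H=\lfloor p^{\eta/2}\rfloor$ put
\[
\Phi(y)=\Big|\sum_{0\leq h_1,h_2<H}e_p(h_1t_1+h_2t_2)\Big|^2 .
\]
If $x^j\in B_U$, then $t_1$ and $t_2$ have representatives of size $O(p^{1-\eta})$. So $\Phi(y(x^j))\geq H^4/2$ for large $p$.

On the other hand, expand the square and apply Lemma \ref{equi} to the off-diagonal terms. The mean of $\Phi(y(x^j))$ over $J$ is $H^2+O(H^4p^{-\delta(\epsilon)})$. Hence $\Pi\mathbf 1_{B_U}(x)\ll p^{-\eta}+p^{-\delta(\epsilon)}$. Summing over $x\in B_U$ proves the lemma.
\end{proof}

\begin{thm}\label{nonvan}
There is a $\delta>0$ such that $L(\varphi)=0$ for at most $O(p^{2-\delta})$ characters $\varphi\in\cF$.
\end{thm}

\begin{proof}
Put $\delta_0=\delta(\frac14)$, $\eta=\delta_0/22$, $Y=p^\eta$ and $R=p^{1-2\eta}$. Fix a smooth function $W:[0,\infty)\to[0,1]$ which equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. Define $g_i$ by
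\[
E_1(z,\Lambda_i)=\sum_{\lambda\in\Lambda_i}\frac{W\big(\Nm\fc_i\,p^2|z+\lambda|^2/R^2\big)}{z+\lambda}+g_i(z).
\]
By \eqref{Zdef} this gives $Z=Z_1+Z_2$, where
\[
Z_1(x)=\sum_{\fa\in x}\varphi_0(\fa)^{-1}W(\Nm\fa/R^2),\qquad Z_2(x)=\frac{g_i(\alpha/p)}{p\,\varphi_0(\fc_i)} .
\]
With $\mu$ denoting the M\"obius function, we use the mollifier
\[
M(\xi)=\sum_{\Nm\fb\leq Y^2,\ (\fb,N)=1}\mu(\fb)\,(\varphi_0\xi)(\fb)^{-1}.
\]
All these $\fb$ are prime to $p$, since $Y^2<p$. Define functions $c_1$ and $c_2$ on $\Delta$ by $\hat Z_1M=1+\hat c_1$ and $\hat Z_2M=\hat c_2$.

Suppose that $L(\varphi_0\xi)=0$. Averaging $L(\varphi_0\xi^j)M(\xi^j)$ over $J$ and using \eqref{orbit}, we find
\[
\widehat{\Pi c_1}(\xi)+\widehat{\Pi c_2}(\xi)=-1 .
\]
By Parseval's identity, the number of such $\xi$ is at most $\#\Delta\cdot\|\Pi c_1+\Pi c_2\|^2$. It remains to bound $\|\Pi c_1\|$ and $\|\Pi c_2\|$ by negative powers of $p$.

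We begin with $c_1$. We have $\hat Z_1M=\sum_\fa b(\fa)(\varphi_0\xi)(\fa)^{-1}$, summed over the integral ideals prime to $Np$, where
\[
b(\fa)=\sum_{\fb\mid\fa,\ \Nm\fb\leq Y^2}\mu(\fb)\,W\big(\Nm(\fa\fb^{-1})/R^2\big).
\]
Here $b(\cO)=1$, and $b(\fa)=0$ if $1<\Nm\fa\leq Y^2$ or $\Nm\fa>p^{2-2\eta}$. In the remaining range $|b(\fa)|\leq p^{o(1)}$, by the divisor bound. For large $p$, distinct ideals of norm at most $p^{2-2\eta}$ have distinct classes in $\Delta$. Hence
\[
|c_1|\leq p^{o(1)}\sum_UU^{-1}\mathbf 1_{B_U},
\]
where $U$ runs over the $O(\log p)$ numbers $2^kY\leq2p^{1-\eta}$ with $k\geq1$. Lemma \ref{ball} now gives $\|\Pi c_1\|\leq p^{-\delta'+o(1)}$.

We turn to $c_2$. The function $g_i$ is smooth on $\C/\Lambda_i$, since $E_1(z,\Lambda_i)-1/z$ is smooth near $0$. It is odd, so its mean is zero. Its derivatives of order at most $4$ are $O((p/R)^5)=O(p^{10\eta})$. So its Fourier coefficient at a non-zero vector $\nu$ of the dual lattice $\Lambda_i^\vee$ is $O(p^{10\eta}|\nu|^{-4})$.

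On the points $\alpha/p$ with $\alpha\in1+\Lambda_i$, the character indexed by $\nu$ is a constant of modulus one times an additive character of $\alpha\bmod p$. This additive character is trivial only if $\nu\in p\Lambda_i^\vee$.

Next, we have
\[
c_2(x)=\sum_\fb\mu(\fb)\varphi_0(\fb)^{-1}Z_2(x[\fb]^{-1}),\qquad\sum_\fb|\varphi_0(\fb)|^{-1}\ll Y .
\]
On a coset of $(\cO/p)^\times$, the function $y(x[\fb]^{-1})$ is a constant unit times $y(x)$. So on each coset, $c_2$ is a linear combination of additive characters of $y(x)$. The absolute values of the coefficients sum to $O(p^{11\eta-1})$, and the coefficient of the trivial character is $O(p^{11\eta-5})$.

Thus $|\Pi c_2(x)|\ll p^{11\eta-1}$ for every $x$. If $x$ is $\frac14$-generic, Lemma \ref{equi} gives $|\Pi c_2(x)|\ll p^{11\eta-1-\delta_0}$. By Lemma \ref{count} there are $O(p^{3/2})$ other elements. Since $\delta_0\leq\frac14$, we conclude that
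\[
\|\Pi c_2\|^2\ll p^{22\eta}\big(p^{-2\delta_0}+p^{-1/2}\big)\ll p^{-\delta_0}. \qedhere
\]
\end{proof}

\end{document}
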